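# Open 4–manifolds with few symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth manifold has few symmetries if each Riemannian metric on it has a finite isometry group. Taylor constructed smoothings of $\mathbb R^4$ with this property. We prove that every connected, orientable, open 4–manifold has such a smoothing, whatever its fundamental group, homology and ends.

The smoothing contains topological balls which cannot be moved off themselves, because each copy of one contributes a prime factor to certain Seiberg–Witten invariants. Circle actions are excluded by keeping those invariants non-zero for both orientations at once.

---

Following Taylor [T2], a smooth manifold has *few symmetries* if no smooth Riemannian metric on it has infinitely many isometries. Our 4–manifolds are connected and oriented, and *open* means non-compact and without boundary. Embeddings of codimension zero are smooth and preserve orientation unless they are called topological.

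A *ball* in a smooth 4–manifold is a flat, topologically embedded, closed 4–ball. To embed a ball is to embed some neighborhood of it. A ball $B\subset M$ is a *barrier* if the image of every embedding of $B$ in $M$ meets $B$. It is *large* if it embeds in no rational homology 4–sphere.

**Theorem.** *Every connected, orientable, open topological 4–manifold has a smoothing with few symmetries. The smoothing can be chosen so that every orientation-preserving self-diffeomorphism fixes every end.*

**Remarks.** Taylor [T2] proved the case of $\mathbb R^4$. Gompf [G4] recast Taylor's barrier spheres as compact sets that cannot be displaced, and showed that other exotic $\mathbb R^4$'s have infinite isometry groups. We keep Taylor's division of the problem into compactness and circle actions. His barriers need the invariant of [T1] to be finite, and his treatment of circle actions needs a contractible manifold, so both steps have to be done differently.

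The theorem applies to every infinite regular cover of a closed orientable 4–manifold, and to $S^1\times Y$ for every open orientable 3–manifold $Y$. It has no analogue in other positive dimensions, where $\mathbb R^n$ has only one smoothing. We do not treat non-orientable manifolds. Nor do we know whether "finite" can be improved to "trivial", even for $\mathbb R^4$.

*Proof.* Theorem 4.1 supplies a smoothing which is enclosed, in the sense of Section 2, and which has a large barrier in every neighborhood of every end. Theorem 1.1 gives the statement about ends, and shows that every isometry group is a compact Lie group. By Theorem 2.1 this group contains no circle, so it is finite. ∎

## 1. Barrier balls and isometries

We begin with the version of [T2; Theorem 1.1] that we need.

**Theorem 1.1.** *If $M$ contains a barrier, the isometry group of any metric on $M$ is a compact Lie group. If every neighborhood of every end contains a barrier, then every orientation-preserving diffeomorphism of $M$ fixes every end.*

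*Proof.* The isometry group is a Lie group [MS]. A sequence of isometries has a convergent subsequence as soon as it converges at one point [KN; proof of Theorem I.4.7]. Let $B$ be a barrier and let $g_n$ be orientation-preserving isometries. There are points $x_n\in B$ with $g_nx_n\in B$. Pass to a subsequence with $x_n\to x$ and $g_nx_n\to y$. Then $g_nx\to y$. So the orientation-preserving subgroup, which has index at most two, is compact.

A diffeomorphism which moves an end carries some neighborhood of that end off itself. This proves the second statement. ∎

## 2. Circle actions on enclosed 4–manifolds

For a closed 4–manifold $X$ with $b^+(X)>1$, let $c(X)\ge0$ be the greatest common divisor of its integer Seiberg–Witten invariants. We use the following facts.

* **(SW1)** If $X$ is symplectic, one of the invariants is $\pm1$ [Ta].
* **(SW2)** If $X$ contains an embedded 2–sphere of square zero which is non-zero in rational homology, then $c(X)=0$ [FS1].
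* **(SW3)** If a connected hypersurface admitting positive scalar curvature separates $X$ into two pieces with $b^+>0$, then $c(X)=0$ [KM1; 3.10, 3.11].
* **(SW4)** If $Z$ is closed and $b_1(Z)=b^+(Z)=0$, then $c(X\#Z)$ divides $c(X)$ [KMT].

A *domain* is a compact, connected, smooth submanifold of codimension zero. Call an open smooth 4–manifold *enclosed* if, for each of its two orientations, it is exhausted by domains $N$ which embed in closed manifolds $X$ so that

* every component of $X-N$ has $b^+>1$, and
* $X$ and its connected double covers have $c\ne0$.

Our aim here is the following.

**Theorem 2.1.** *Let $M$ be enclosed, and suppose that the complement of every compact subset contains a large ball. Then $S^1$ does not act smoothly and effectively on $M$.*

We first restrict the hypersurfaces in $M$. For a related use of such hypersurfaces see [CMM].

**Lemma 2.2.** *Let $M$ be enclosed, and let $H\subset M$ be a hypersurface which is a connected sum of spherical space forms and copies of $S^1\times S^2$. Then $H$ bounds a domain in $M$ whose interior contains no large ball.*

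*Proof.* Take $N\subset X$ as above, with $H$ in the interior of $N$. Suppose $H$ does not separate $X$. The double cover dual to $H$ is then separated by two copies of $H$ into two copies of $X-H$. Tube the copies of $H$ together along an arc. Surfaces can be pushed off an arc, so both sides still have $b^+>0$. This contradicts (SW3).

So $H$ separates $X$, and by (SW3) one side $D$ has $b^+=0$. Then $D$ contains no component of $X-N$, so $D\subset M$. Since $M$ is open, $H$ bounds only one domain in $M$. The same argument for the other orientation therefore gives $b^-(D)=0$.

Attach 3–handles to $D$ along the 2–spheres of the $S^1\times S^2$ summands. The intersection form is still zero, and the boundary is now a rational homology sphere. So the double has $b_2=0$. Surgery on circles, which can be chosen to miss any given ball, turns the double into a rational homology sphere. ∎

*Proof of Theorem 2.1.* Suppose there is an action. Each component of the fixed set is a point or an orientable surface.

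*Every fixed component is compact.* Suppose $\Phi$ is not. Choose an invariant domain $N$ which meets $\Phi$, has a large ball in its interior, and has no bounded complementary component. Then $\Phi$ meets a component $H$ of $\partial N$. A closed orientable 3–manifold on which $S^1$ acts non-trivially with fixed points is a connected sum of lens spaces and copies of $S^1\times S^2$ [R]. The outer side of $H$ is unbounded, so the domain given by Lemma 2.2 contains $N$. This is a contradiction.

*There are at most two fixed components.* In complex coordinates compatible with the orientation, an isolated fixed point has weights $(a,b)$ or $(a,-b)$, with $a,b>0$ coprime. Reversing the orientation exchanges the two types. Blowing up a point of type $(a,b)$ with $a<b$ creates one of type $(a,b-a)$, and blowing up one of type $(1,1)$ creates a fixed sphere.

So if there are three fixed components, then for one of the orientations some blow-up of $M$ has two closed fixed surfaces. As in [Ba], join their images in the orbit space by an arc through principal orbits. Its preimage is a sphere of square zero which meets one of the surfaces exactly once. This contradicts (SW2) and (SW4).

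Now choose an invariant domain $K$ containing the fixed set and a large ball. Choose a large ball $B$ outside $K$, and an invariant domain $N$, disjoint from $K$, with $B$ in its interior. Then $N$ is a circle bundle over the compact orientable 3–orbifold $O=N/S^1$. Let $e$ be its rational Euler class.

*The class $e$ vanishes on each closed, connected, orientable 2–suborbifold of positive Euler characteristic.* Otherwise the preimage of the suborbifold is a spherical space form. By Lemma 2.2 it bounds a domain $D$, which is invariant and misses $K$. The action on $D$ has no fixed points, so its Euler class vanishes on $\partial(D/S^1)$, a contradiction.

A Seifert fibration over a bad 2–orbifold has non-zero Euler number, so $O$ has no bad 2–suborbifold. By the orbifold theorem, $O$ is the quotient of a compact 3–manifold by a finite group [BLP]. By the equivariant sphere theorem [MY], $\pi_2$ of that manifold is generated, as a module, by an invariant family of disjoint embedded spheres. After replacing each sphere by two parallel copies, we may assume that they cover orientable suborbifolds of $O$. Hence $e$ pulls back to zero on the universal cover $\widetilde O$ of the interior of $O$. It follows that $\widetilde O\times\mathbb R$ covers the interior of $N$. Thus $B$ embeds in $Q\times\mathbb R$ for some domain $Q\subset\widetilde O$.

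We finish as in [T2; Section 2]. Since $H_1(\widetilde O)=0$, each component of $\partial Q$ separates, and $H_1(Q)$ is generated by classes on $\partial Q$ which die outside $Q$. These span an isotropic subspace on each component. Cap off $Q$ by handlebodies which kill these subspaces. This embeds $Q$ in a punctured rational homology 3–sphere $Y$. So $B$ embeds in the double of $Y\times[0,1]$, a rational homology 4–sphere. But $B$ is large. ∎

## 3. A construction of good smoothings

A *summing torus* is a symplectic torus of square zero. It has disjoint parallel copies, and after rescaling we can form symplectic sums along them [G1]. Call an open smooth 4–manifold *good* if, for each of its two orientations, it is exhausted by domains $N$ which embed in closed symplectic manifolds $X$ with a summing torus in every component of $X-N$. This section is devoted to:

**Theorem 3.1.** *Every orientable open topological 4–manifold has a good smoothing.*

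For interiors of 2–handlebodies this follows from Gompf's Stein smoothings [G2, G3]. The difficulty is with 3–handles, and we deal with it by means of surface bundles.

A *stabilization* is a connected sum with a locally finite family of copies of $\pm\mathbb{CP}^2$. For an open manifold this is the same as an end sum with punctured copies of $\pm\mathbb{CP}^2$. Two manifolds are *stably diffeomorphic* if they have diffeomorphic stabilizations. Adding $S^2$–bundles over $S^2$ as connected summands preserves the stable diffeomorphism type.

We will twice use the following case of Kreck's theorem [Kr], valid both smoothly and topologically. Suppose two compact 4–manifolds have the same boundary and the same fundamental group $\pi$, that their maps to $K(\pi,1)$ agree on the boundary, and that their union is null-bordant over $K(\pi,1)$. Then they become isomorphic, relative to the boundary, after finitely many stabilizations.

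We also note that *every Stein domain embeds in a closed symplectic manifold, missing a summing torus.* Indeed, take its boundary sum with the plumbing of the disk cotangent bundles of $T^2$ and $S^2$, and cap off [EH]. The Lagrangian torus is homologically essential, so a perturbation makes it symplectic [G1; Lemma 1.6].

**Lemma 3.2.**

(a) *A one-ended manifold is good if, for each orientation, every compact subset embeds in a closed symplectic manifold missing a summing torus.*

(b) *A connected open subset $V$ of a good $U$ is good if no neighborhood of an end of $V$ has compact closure in $U$.*

(c) *An end sum of a good manifold with other good manifolds, along a locally finite family of rays, is good.*

(d) *Punctured $\mathbb{CP}^2$ has a good smoothing.*

*Proof.* For (a), use domains with connected boundary.

For (b), take a domain $N\subset V$ with no bounded complementary component, and a larger domain $N'\subset U$ embedded in $X$ as in the definition. Each component of $\partial N$ can be joined in $V-N$ to a point outside $N'$. So each component of $X-N$ contains one of $X-N'$.

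For (c), the end sum is exhausted by boundary sums of domains in finitely many summands, each with no bounded complementary component. Embed these domains as in (b). Sum the closed manifolds along tori in the complementary components that face the feet of the connecting 1–handles, keeping spare parallel tori. Then insert the 1–handles.

For (d), replacing the 2–handle by a suitable Casson handle gives a Stein smoothing, for either orientation [G2]. As in [G3], take a common refinement of the two Casson handles. It embeds in both, so (a) applies. ∎

Let $\Sigma$ be a closed surface of genus $g\geq1$. A *cap* $C$ is obtained from $\Sigma\times S^1\times[0,1]$ by attaching finitely many 2–handles on top and deleting the upper boundary. It can be glued in place of the tubular neighborhood of a square zero copy of $\Sigma$.

**Lemma 3.3.** *Every cap $C$ has a smoothing $C^*$, unchanged near $\partial C$, with the following property. For any orientations of $C$ and $\Sigma$, each compact subset of $C^*$ embeds in the exterior of a symplectic square zero copy of $\Sigma$ in a closed symplectic manifold. The embedding identifies the two boundaries as circle bundles over $\Sigma$, and misses a summing torus in that exterior.*

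*Proof.* Start with an elliptic K3 surface with a section. If $g=1$, let $\Sigma$ be a fiber. Otherwise smooth the union of the section and $g$ fibers, and blow up $2g-2$ of its points. View K3 as the fiber sum of two rational elliptic surfaces. There is a Lagrangian rim torus $T$ which, together with a dual sphere, misses the section and $\Sigma$. Perturb the form to make $T$ symplectic. Each of $\Sigma$ and $T$ has a dual sphere missing the other, so the exterior $Z$ of $\Sigma$, with $T$ deleted, is simply connected.

Fix orientations and identify $\partial C$ with $\partial Z$. The attaching circles of $C$ bound immersed disks in $Z$. Sums with $\pm\mathbb{CP}^2$ remove their intersections and correct their framings. So $C$ embeds in a finite stabilization of $Z$. Regard this as an end sum along rays running to $T$, and resmooth the summands by 3.2(d). The argument for 3.2(c) shows that the induced smoothing of $C$ has the required property for the chosen orientations.

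This smoothing is standard on the collar. By Quinn [Q; 2.2.4], each of its resmoothed 2–handles contains a Casson handle attached along the same framed circle. Take common refinements over all the choices of orientation. Casson handles are homeomorphic to open 2–handles [FQ], so this gives $C^*$. ∎

For the next three lemmas $M$ is smooth and one-ended. Write $M=W_0\cup W_1\cup\cdots$, where each $W_i$ is a domain and each $Y_i=W_{i-1}\cap W_i$ is a connected hypersurface. Fix a spin$^c$ structure $\mathfrak s$ on $M$; see [GS; Section 5.7].

Choose an open book $(\Sigma_i,h_i)$ on $Y_i$, with connected binding, whose plane field induces $\mathfrak s$. This is possible because each plane field is homotopic to a contact structure, which is carried by an open book; see [GG]. Collapsing the boundary torus onto the binding gives a degree one map $u_i$ from the mapping torus of $h_i$ to $Y_i$. The open book $(\Sigma_i,h_i^{-1})$ on $-Y_i$ also induces $\mathfrak s$, since the two plane fields agree away from the null-homologous binding. Put $\Sigma_0=\emptyset$.

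A *model* of $W_i$ consists of the following.

* A compact connected surface $G$ containing disjoint copies of $\Sigma_i$ and $\Sigma_{i+1}$.
* A bundle with fiber $G$, trivialized along $\partial G$, over a compact connected surface with one boundary circle. Over that circle it is the mapping torus of $h_i^{-1}\cup h_{i+1}\cup\mathrm{id}$.
* A map of the total space to $W_i$. It equals $u_i$ and $u_{i+1}$ on the mapping tori of the two pages. On the rest of the boundary it is given by a fixed map $\varphi$ of the fiber.

Two changes to a model are always allowed. We may glue a surface to $G$ along part of $\partial G$, extending the bundle as a product and $\varphi$ in any way. We may also change $\varphi$ by a homotopy fixed on the pages.

**Lemma 3.4.** *Each $W_i$ has a model.*

*Proof.* The first part adapts the method of Etnyre and Fuller [EF]. Write $W=W_i$, and let $(\Sigma,h)$ be the open book on $\partial W$. Take a handle decomposition without 4–handles, and let $V$ be the union of the handles of index at most two. Seen from $\partial W$, the 3–handles are 1–handles. Put their feet on the binding, so that each has the form $(\text{band})\times D^2$. Then $\partial V$ has an open book with page $\Sigma\cup\text{bands}$ and monodromy $h\cup\mathrm{id}$. It induces $\mathfrak s$, because it does so away from some tubes $S^2\times I$, and $H^2(S^2\times I,\partial)=0$.

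By Harer's theorem (see [EF]), $V$ has an achiral Lefschetz fibration over the disk whose fibers have boundary. We can make this induce $\mathfrak s$ too. Once the tangent bundle of the fiber is trivialized, the induced spin$^c$ structure is described by the cochain of winding numbers of the vanishing cycles. Adding $2x$ to this cochain changes the structure by the class of $x$. Sliding a vanishing cycle over one positive and one negative Hopf band changes its winding number by $\pm2$, with either sign, and leaves $V$ unchanged [EF; Section 5]. Such changes generate $H^2(V)$.

Two open books inducing the same spin$^c$ structure become isotopic after positive and negative Hopf plumbings [GG; Theorem 1]. Plumbings on our second open book extend over the Lefschetz fibration. A plumbing on the first adds a band to the page and a Dehn twist to the monodromy. It amounts to a 1–handle and a cancelling Lefschetz 2–handle in a collar of $\partial V$. Add these 2–handles to the fibration and these 1–handles to the collar of $\partial W$.

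Now $W$ is the union of two pieces. One is an achiral Lefschetz fibration over the disk, with fiber $G=\Sigma\cup\text{bands}$ and boundary monodromy $h\cup\mathrm{id}$. The other deformation retracts to $\partial W\cup\text{bands}$. Deforming the inclusion of the first piece accordingly gives a model, except that it has singular fibers.

We trade these for genus in the base, as in [KM2]. Add to $G$ a boundary summand of genus three on which $\varphi$ is constant. Let $D$ be a small disk about a critical value. Let $A$ be the union of an annulus about the vanishing cycle, the new summand, and a band joining them. Over $D$ the fibration is the union of a product and a piece with fiber $A$. The map to $W$ is null-homotopic on the latter piece, which retracts to the summand.

The mapping class group of $A$ is perfect [FM; Section 5.1]. So the Dehn twist is the boundary monodromy of an $A$–bundle over a surface $D'$ with one boundary circle. Replace $D$ by $D'$, and use a degree one map $D'\to D$ to map the product part to $W$. The resulting map on the boundary of the $A$–bundle is null-homotopic, so it extends. ∎

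**Lemma 3.5.** *There are a bundle $E$ over a closed surface $S$ of genus four, with fiber a one-ended surface $F$, and a proper degree one map $f\colon E\to M$, such that:*

(i) *over some once-punctured torus $S_0\subset S$, the bundle is a product and $f$ depends only on the fiber coordinate;*

(ii) *the same holds, compatibly, over all of $S$ for a neighborhood of some ray in $F$;*

(iii) *every compact subset of $E$ embeds fiberwise in a bundle over $S$ whose fiber is closed, of genus at least two.*

*Proof.* First we normalize the models. Glue a mirror copy of $\Sigma_i$ to $\Sigma_i$, along a boundary arc missed by the bands of both adjacent models, and map it to $Y_i$ as the page. The boundary of the enlarged page is null-homotopic in $Y_i$; fix a null-homotopy. Double each $G$, mapping the new half as a fiber is mapped, and remove a small disk. Homotope $\varphi$ so that it is constant on the new boundary circle and performs the fixed null-homotopy on an outer collar of each enlarged page.

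Now write $\Sigma_i$ for the enlarged page with its collar, and extend $h_i$ by the identity. Thus $u_i$ is constant on the boundary torus, and $\partial G$ is one circle on which $\varphi$ is constant.

Next we make all the bases equal, by a geometric form of the displacement trick of [BIP]. Let $S'$ be a compact surface with one boundary circle. Let $\theta\colon S'\to S^1$ be onto on $\pi_1$ and equal to 1 near the boundary, and let $D$ be the disk $|z|\le2$. The surface
$$S'_d=\{(z,s)\in D\times S' : z^d=\theta(s)\}$$
is a connected $d$–fold cover of $S'$ with $d$ boundary circles. It is framed by the radial direction.

Suppose given a $G$–bundle over $S'_d$, trivialized along the circle $\partial G$, and a map to $M$ which is constant along $\partial G$. Replace a tubular neighborhood of $S'_d$ by this bundle, and extend the map by the constant. We obtain a bundle over $S'$ whose fiber is $D$ with $d$ disks replaced by copies of $G$. Its boundary monodromy is the union of the $d$ given ones. Call this *pushing forward*.

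Take $S'$ to be a surface $S_1$ of genus two, so that $S'_d$ has genus $d+1$. After adding handles to the base of a model, we can identify that base, less $d-1$ disks, with some $S'_d$. Homotope the map so that over these disks it depends only on the fiber coordinate, and push forward. Each $W_i$ now has a model over $S_1$. Call its fiber $G_i$.

Let $F$ be the plane with a small disk about each point $(i,0)$, $i\geq0$, replaced by $G_i$. The models, extended by the product, form an $F$–bundle over $S_1$. On the planar part put $\varphi(z)=\lambda(|z|)$, where the path $\lambda$ is constant near $i$ with value $\varphi(\partial G_i)$.

There are two copies of $\Sigma_i$ in $F$, with boundary monodromies $h_i$ and $h_i^{-1}$. Join their boundaries by an arc running through $G_{i-1}$, along the axis, and through $G_i$. Keep these arcs disjoint from each other and from the interiors of the pages. Choose $\lambda$ on $[i-1,i]$ to lie in $W_{i-1}\cup W_i$, so that $\varphi$ takes the arc to a loop which is null-homotopic there. By a homotopy carried out over a collar of $\partial S_1$, make $\varphi$ constant on a thin pair of pants containing the arc and the two circles.

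Let $S_2$ be a torus with one boundary circle, and form its double cover as above. Map the cover to $S^1$ with degrees $-1$ and $1$ on its two boundary circles. Pull back the mapping torus of $h_i$ together with $u_i$, and push forward. The fiber of the result is our pair of pants with its two pages attached. Do this for all $i$, and use the product and $\varphi$ on the rest of $F$. This bundle over $S_2$ matches the one over $S_1$ along the boundary, and so do the maps. Glue them, and pull back to a surface with one more handle by pinching that handle. This defines $E$ and a proper map $f$. Property (i) is clear, and (ii) holds for a ray in the negative axis.

A generic point of $W_0$ has preimages only in the model of $W_0$. Indeed, the other pieces map into other $W_i$ or factor through complexes of dimension at most three. The boundary of this model maps to $Y_1$ with degree one, apart from a part which factors through a surface. So $f$ has degree one.

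For (iii), repeat the construction with $W_0,\dots,W_n,-W_n,\dots,-W_0$, and close the plane up to a sphere. ∎

In a 4–manifold with a proper map to $M$, call a locally finite family of loops *null* if their images bound a locally finite family of singular disks in $M$. If disjoint circles in a 4–manifold bound a locally finite family of singular disks there, they also bound such a family of disjoint embedded disks: push the double points off the edges. Surgery on them then preserves the stable diffeomorphism type.

**Lemma 3.6.** *There is a null family $\Gamma$ of disjoint framed circles in $E$ with this property: surgery on any null family of disjoint framed circles containing $\Gamma$ gives a manifold stably diffeomorphic to $M$.*

*Proof.* Make $f$ transverse to the $Y_i$. Since $\Omega_3(Y_i)=H_3(Y_i)$, the degree one map $f^{-1}(Y_i)\to Y_i$ is bordant to the identity. These bordisms close up $f^{-1}(W_i)\sqcup-W_i$ to a class in $\Omega_4(W_i)$. As $H_4(W_i)=0$, this class is detected by the signature. We conclude that there is a bordism from a stabilization $M'$ of $M$ to $E$, with a proper map to $M$ extending the collapse and $f$.

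Take a locally finite handle decomposition of the bordism, and let $L$ be the level between the 2–handles and the 3–handles. Then $L$ is obtained from $M'$, and also from $E$, by adding disjoint 4–spheres, then doing 0–surgeries, then doing 1–surgeries. Join each such 4–sphere to $M'$ or $E$, respectively, by a further 0–surgery on $L$. Since $M$ is one-ended, this can be done locally finitely, keeping a proper map to $M$. Now $L$ comes from either side by 0–surgeries and 1–surgeries alone.

For each 0–surgery on either side, choose a circle which runs once through its tube and through no other tube on that side. These circles can be chosen to form a null family. Indeed, $M'$ and $E$ are one-ended, and over a connected neighborhood of infinity in $M$ the unbounded component of the preimage maps with degree one, hence onto on $\pi_1$.

Regard all these circles as lying in $L$, and do surgery on them. This cancels the tubes. The result is obtained from $E$ by surgery on a family $\Gamma$ of circles, and from $M'$ by surgery on another family. Both families are null, because the map to $M$ extends properly over the traces. By general position, any further null family in $E$ can be carried over to $M'$. A null family in $M'$ bounds a locally finite family of disks in $M'$, and the lemma follows. ∎

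*Proof of Theorem 3.1.* Smooth the given manifold [Q]. Choose a locally finite family of disjoint rays such that every neighborhood of every end contains one. Join all of them to a single copy of $\mathbb R^4$ by 1–handles at infinity. The result $M$ is one-ended, and by 3.2(b) it is enough to find a good smoothing of $M$.

Take $E$ and $\Gamma=\{\gamma_k\}$ as above. Adding trivial circles, we may assume $\Gamma$ is infinite. We will kill these circles along sections, in the spirit of [G1].

Choose points $p_k$ tending to infinity on the ray of 3.5(ii), and let $\sigma_k$ be the constant section through $p_k$. View $F$ as a fiber over $S_0$. Each $\gamma_k$ is homotopic to a loop in $F\cup\sigma_k$: push it over the 1–skeleton of $S$, and slide each passage over an edge into $\sigma_k$. Since $S$ has finitely many cells and $F$ is one-ended, these homotopies can be chosen locally finite. Deleting the segments in $\sigma_k$ leaves a loop $\delta_k$ in $F$. As $f$ is constant on $\sigma_k$, the $\delta_k$ form a null family.

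Choose disjoint, parallel, non-separating annuli $A_k\subset S_0$, and a point $q_k$ on the ray next to $p_k$. Base $\delta_k$ at $q_k$ and make it miss the other chosen points. Let $\sigma'_k$ be the section which is constant at $q_k$ outside $A_k$, and which runs once around $\delta_k$ as $A_k$ is crossed. The sections $\sigma_k,\sigma'_k$ are disjoint, locally finite and of square zero.

In a tubular neighborhood of each section choose finitely many disjoint circles generating its fundamental group. Together they form a null family. Surgery on it gives a manifold $E'$ in which each tubular neighborhood has become a simply connected piece $Q$. In $E'$ the loops of $\sigma_k$ and $\sigma_k'$ die, hence so does $\delta_k$, and hence so does $\gamma_k$. These null-homotopies are locally finite. So surgery on $\Gamma$ preserves the stable diffeomorphism type of $E'$. By Lemma 3.6, $E'$ is stably diffeomorphic to $M$.

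Replace each $Q$ by a simply connected cap, obtaining an open manifold $U$. Let $\overline C$ be such a cap with its upper boundary restored, and let $V$ be a compact simply connected manifold bounded by that upper boundary. By Kreck's theorem, $\overline C$ and $Q\#V$ are stably diffeomorphic relative to the boundary. So a stabilization of $U$ contains the complement of a locally finite family of smooth balls in a stabilization of $M$.

That complement contains a copy of $M$. To see this, join the balls and the added summands to infinity by a locally finite family of disjoint rays, and delete a regular neighborhood of them all. The summands added to $U$ can be slid into the caps, finitely many to each, where they become extra 2–handles. We may therefore assume that $M\subset U$.

Resmooth each cap by Lemma 3.3. A compact subset of $U$ meets finitely many caps. By 3.5(iii), the corresponding sections and the rest of the compact set lie in a closed surface bundle. For either orientation this bundle has a symplectic form for which these sections are symplectic [Th]. Sum along them with the manifolds of Lemma 3.3. The compact set then embeds in a closed symplectic manifold, missing a summing torus. By 3.2(a), the smoothing induced on $M$ is good. ∎

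## 4. A construction of barrier balls

It remains to prove:

**Theorem 4.1.** *Every orientable open topological 4–manifold has an enclosed smoothing with a large barrier in every neighborhood of every end.*

Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil. Let $X_J$ be the 4–ball with a 0–framed 2–handle attached along $J$. Add a $(-2)$–framed 2–handle along a meridian of $J$ to get a manifold $P$ with $b^+=1$. The knot $J$ has a Legendrian representative with $tb=1$, so $P$ is a Stein domain [GS; Chapter 11]. It also has unknotting number one and Alexander polynomial one, which makes it the usual source of large exotic $\mathbb R^4$'s [GS; Section 9.4].

The next lemma localizes Fintushel–Stern link surgery [FS2] on the twisted Whitehead links.

**Lemma 4.2.** *There are smoothings $R_n$ of $\mathbb R^4$ and balls $B_n\subset R_n$, for $n\in\mathbb Z$, such that:*

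(i) *$(R_n,B_n)$ is obtained from $(R_0,B_0)$ by surgery on a fixed torus $T$ inside $B_0$, killing the curve $\mu+n\lambda$, where $\mu$ is the meridian and $\lambda$ is a fixed push-off of a curve on $T$;*

(ii) *$R_1$ is good;*

(iii) *the interior of $B_0$ contains $-X_J$.*

*Proof.* Let $L_1\cup L_2\cup L_3$ be the Borromean rings. Let $H_n$ be the exterior of $L_1\cup L_2$ after $1/n$ surgery on $L_3$. Write each boundary component of $S^1\times H_n$ as $(S^1\times\text{meridian})\times\text{longitude}$. Glue to each a simply connected cap with odd intersection form, smoothed as in Lemma 3.3. Call the result $K_n$.

The $K_n$ differ by surgeries on the null-homologous torus $T=S^1\times L_3$, with $\lambda$ the longitude of $L_3$. By van Kampen's theorem, $K_0$ is simply connected and $\pi_1(K_0-T)=\mathbb Z$. This group is generated by $\mu$, and $\lambda$ is trivial in it.

The manifold $H_1$ is the exterior of the fibered Whitehead link. So 0–surgery on that link is a torus bundle over the circle, with the surgery cores as sections. Its product with $S^1$ is symplectic for both orientations, and the cores give summing tori. By Lemma 3.3, $K_1$ is good.

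The manifold $H_0$ is the exterior of the unlink, and a splitting sphere has square zero in $K_0$. Take an arc between the boundary tori which crosses this sphere once. Its product with $S^1$, closed up by disks in the caps, is an immersed dual sphere, and we may choose it to have odd square. Remove its double points by tubing into parallel copies of the splitting sphere. We see that $K_0$ has $\mathbb{CP}^2\#-\mathbb{CP}^2$ as a connected summand.

The unknotting homotopy of $J$ gives an immersed disk in the 4–ball with one double point, whose complement has cyclic fundamental group. Blow up the double point, with the sign which makes the disk null-homologous. This gives a null-homologous embedding of $-X_J$ in the connected summand. Let $S$ be its core, a sphere with one cone point. Then $\pi_1(K_0-S)=\mathbb Z$.

Make $S$ transverse to $T$. The group $\pi=\pi_1(K_0-S-T)$ is generated by finitely many meridians of $S$ and of $T$. By finger moves of $S$ through $T$, make each of the former commute with each of the latter. They then generate commuting normal subgroups, each with quotient $\mathbb Z$. The commutator subgroup lies in their intersection, so it is central. Thus $\pi$ is nilpotent, and so it is generated by one meridian of each surface. Hence $\pi=\mathbb Z^2$, detected by linking numbers with $S$ and $T$. A regular neighborhood $A$ of $S\cup T$ is a plumbing of $-X_J$ with $T^2\times D^2$, with equally many points of each sign.

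By Freedman's theorem, $-X_J$ embeds topologically in $\mathbb R^4$ with infinite cyclic complementary group, and its smoothing extends over $\mathbb R^4$ [FQ]. Add a disjoint unknotted torus and make finger moves in the same way, to get a plumbing $A'$. After further finger moves, $A$ and $A'$ have the same number of plumbing points and so are diffeomorphic.

We can choose the diffeomorphism to match the linking homomorphisms $H_1(\partial A)\to\mathbb Z^2$. They agree on the two meridians. The other generators are push-offs of two curves in $T$, and loops which pass from $T$ to $S$ at one plumbing point and return at a fixed one. On the curves in $T$, correct the linking with $S$ by pushing a plumbing point around $T$, and the linking with $T$ by changing the framing. Each remaining loop crosses a small circle in $S$ about its plumbing point. A Dehn twist of $S$ about this circle changes its linking with $T$ by one. A full rotation of the normal disks across the circle changes its linking with $S$ by one.

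Topologically, $K_0$ is the interior of a compact smoothable manifold $\overline K$. Compare
$$\overline K-\operatorname{int}A\qquad\text{and}\qquad (S^4-\operatorname{int}A')\#\overline K .$$
Both have fundamental group $\mathbb Z^2$. Their maps to $K(\mathbb Z^2,1)=T^2$ agree on $\partial A$ and are trivial on $\partial\overline K$. Their union has zero signature and zero Kirby–Siebenmann invariant, and these detect 4–dimensional topological bordism over $T^2$. By Kreck's theorem they are stably homeomorphic relative to the boundary.

So after finitely many stabilizations of $K_0$ away from $A$, the set $A$ lies inside a ball $B_0$ with $\pi_1(B_0-T)=\mathbb Z$. Realize the stabilizations as end sums with good smoothings of punctured $\pm\mathbb{CP}^2$, along rays missing $A$. Let $R_0$ be $B_0$ with an open collar added, and define $(R_n,B_n)$ by (i).

Since $\lambda$ is trivial in $\pi_1(B_0-T)$, the manifold $B_n$ is simply connected. It has Euler characteristic one and boundary $S^3$. By Freedman's theorem it is a ball, and $R_n$ is homeomorphic to $\mathbb R^4$. Finally, $R_1$ lies in an end sum of $K_1$ with good manifolds, so it is good by 3.2(a) and 3.2(c). ∎

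**Lemma 4.3.** *Let $X_1$ be closed with $b^+>1$, and suppose it contains $B_1$ with either orientation. Let $X_n$ be the result of replacing $B_1$ by $B_n$.*

(a) *For odd $n$, the Seiberg–Witten invariants of $X_n$ and $X_1$ agree modulo 2.*

(b) *If $B_1$ has its given orientation and misses a copy of $P$, then $c(X_n)=|n|\,c(X_1)$.*

*Proof.* Fix a spin$^c$ structure on the exterior of $T$ which is trivial on the boundary. By [MMS], the sum of the invariants of its extensions is a linear function of the curve killed by the surgery. The core torus lies in a ball, so there is exactly one extension to each $X_n$, and every spin$^c$ structure on $X_n$ arises in this way. With suitable signs we get
$$SW_{X_n}=(1-n)\,SW_{X_0}+n\,SW_{X_1}.$$
This proves (a).

In case (b), $X_0$ contains disjoint copies of $-X_J$ and $P$. Join the 0–handles of $-X_J$ and of $X_J\subset P$ by a 1–handle. The knot $J$ and its mirror image cobound an annulus in the resulting 4–ball. With the cores of the two 2–handles it forms a sphere of square zero. This sphere has intersection number $\pm1$ with the class of the second 2–handle of $P$. So $SW_{X_0}=0$ by (SW2). ∎

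*Proof of Theorem 4.1.* Let $M_0$ be a good smoothing, given by Theorem 3.1. Choose an infinite, locally finite family of disjoint rays such that every neighborhood of every end contains infinitely many of them. Label the rays by distinct odd primes $p_1,p_2,\dots$. Let $M$ be the end sum of $M_0$ with $R_{p_j}$ along the $j$th ray, for all $j$. Then $M$ is homeomorphic to $M_0$, and every neighborhood of every end contains some $B_{p_j}$.

Using $R_1$ in place of every $R_{p_j}$ gives a good manifold, by 3.2(c). Fix either orientation. As in the proof of 3.2(c), this manifold is exhausted by domains which contain the balls of the first $k$ summands and miss the others. Embed such a domain in a closed symplectic manifold as in the definition of good. Since $P$ is Stein, further symplectic sums put two disjoint copies of $P$ in each complementary component. Now perform the $k$ torus surgeries. We obtain a domain $N\subset M$ embedded in a closed manifold $X$, and these domains exhaust $M$.

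By (SW1) and 4.3(a), $X$ has an odd Seiberg–Witten invariant. So does each connected double cover of $X$, since it comes from a symplectic manifold by the same surgeries in the lifted balls. Hence $M$ is enclosed.

For the given orientation, 4.3(b) shows that
$$c(X)=p_1p_2\cdots p_k .$$
Let $p$ be one of our primes, and suppose some embedding of $B_p$ in $M$ has image disjoint from $B_p$. Choose $N$ to contain both copies. Applying 4.3(b) to each in turn shows that $p^2$ divides $c(X)$, which is false. So $B_p$ is a barrier.

Finally, suppose $B_p$ embeds in a rational homology 4–sphere $Z$. Take a closed symplectic $X'$ containing two disjoint copies of $P$. Then $c(X'\#Z)=1$ by (SW1) and (SW4), while $p$ divides $c(X'\#Z)$ by 4.3(b). So $B_p$ is large. ∎
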